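\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newcommand{\ten}{\otimes}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\cz}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathcal R}
\newcommand{\U}{\mathcal U}
\newcommand{\B}{\mathcal B}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\allowdisplaybreaks

\begin{document}

\title[Completely isometric embedding of OH]{Completely isometric embedding of OH and the sharp logarithmic `little Grothendieck inequality'}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
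We show that OH is completely isometric to a subspace of the predual of a von Neumann algebra with QWEP, and that this algebra cannot be injective. More generally, for $1\le p<q\le2$ every noncommutative $L_q$ space embeds completely isometrically into a noncommutative $L_p$ space. This answers questions of Haagerup/Musat and Junge/Parcet. The embedding yields the asymptotics of the operator space projection constant of OH$_n$:
\[ \frac{n}{\la_{cb}(OH_n)^2}=\frac{81\sqrt3}{128\pi}\,(\ln n+\ln\ln n)+O(1). \]
The best constant in the logarithmic `little Grothendieck inequality' has the same expansion.
\end{abstract}
\maketitle

{\bf Contents:}
\begin{enumerate}
\item[0.] Introduction and notation.
\item[1.] Preliminaries.
\item[2.] Balanced operators.
\item[3.] Embedding of OH and $L_q$.
\item[4.] Norm calculations.
\item[5.] The projection constant of OH$_n$.
\item[6.] Injective von Neumann algebras.
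\end{enumerate}

\setcounter{section}{-1}
\section{Introduction and notation}

Gaussian variables span an isometric copy of $\ell_2$ in $L_1$. Because nothing is lost in this embedding, it produces exact constants, such as the projection constant of $\ell_2^n$. For operator spaces the part of $\ell_2$ is played by Pisier's space OH \cite{P1}. Junge \cite{J} found a completely isomorphic embedding of OH into the predual of a von Neumann algebra with QWEP, i.e. a quotient of a $C^*$-algebra with the weak expectation property. The algebra can be hyperfinite \cite{J2}, but it cannot be semifinite \cite{P3}. The smallest distortion known to us is $\sqrt2$. It is due to Haagerup/Musat \cite{HM}, who left open whether a completely isometric embedding exists.

Following work of Xu \cite{X}, Junge/Parcet \cite{JP} embedded $L_q(M)$ completely isomorphically into a space $L_p(N)$ for $1\le p<q\le 2$. In analogy with the Banach space results of \cite{BDK,J0}, they asked for a complete isometry. Our first result answers both questions.

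\medskip\noindent{\bf Theorem 1.} {\it OH is completely isometric to a subspace of the predual of a von Neumann algebra with QWEP. More generally, let $1\le p<q\le2$ and let $M$ be any von Neumann algebra. Then $L_q(M)$ embeds completely isometrically into $L_p(N)$ for some von Neumann algebra $N$. If $q=2$ or $M$ is QWEP, then $N$ may be chosen QWEP.}\medskip

Earlier embeddings of OH pass through a quotient of $R\oplus C$ and a Khintchine type inequality, which costs a constant. We obtain an asymptotic equality instead. Let $\D=L_\infty[e^{-\ell/2},e^{\ell/2}]$, with Lebesgue measure as its trace. Let $A\in\D$ be the function $t^{-3/4}$ and let $(c_k)$ be a circular system over $\D$, normalized as in section 1.

\medskip\noindent{\bf Theorem 2.} {\it Let $\gamma=16\sqrt\pi/3^{9/4}$. For all $x_1,\dots,x_n\in M_m$,
\[ \lim_{\ell\to\infty}\frac1{\gamma\ell}\Big\|\sum_k x_k\ten Ac_kA\Big\|_1=\Big\|\sum_kx_k\ten e_k\Big\|_{S_1^m[OH]} . \]}

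The norm on the right is an infimum over two matrix weights. The optimal weights solve a scaling equation of the kind studied by Gurvits \cite{Gu}. The distribution of a power function absorbs a matrix tensor factor, and for the exponent $3/4$ the scaling equation makes the coefficients $x_k$ disappear from the distribution of the sum. Operator scaling has been applied to determinants of matrix-valued semicircular elements by Mai/Speicher \cite{MS}.

We now turn to the projection constant $\la_{cb}(OH_n)$, the infimum of $\|P\|_{cb}$ over all projections $P:\B(\ell_2)\to OH_n$. The main estimate in \cite{J} is
\[ \frac1{108}\sqrt{\frac n{1+\ln n}}\le\la_{cb}(OH_n)\le288\pi\sqrt{\frac{2n}{1+\ln n}} . \]
A lower bound of this order is due to Pisier/Shlyakhtenko \cite{PS}. Junge/Xu \cite{JX} obtained two-sided estimates, again up to constants, for a large class of homogeneous Hilbertian spaces. Let $K_n$ be the best constant such that
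\[ \sum_k\|u(x_k)\|^2\le K_n\|u\|_{cb}^2\Big\|\sum_k\bar x_k\ten x_k\Big\|_{\min} \]
for all $u:\B(H)\to OH$ of rank at most $n$ and all finite sequences $(x_k)$. By \cite[Lemma 2.1]{J}, $K_n$ is also the best constant for majorizing positive sesquilinear jointly completely bounded forms of rank at most $n$ by integral forms. It has order $\ln n$ by \cite{PS,J}.

\medskip\noindent{\bf Theorem 3.} {\it Let $\kappa=2/\gamma^2=81\sqrt3/(128\pi)$. There is a constant $C$ such that for all $n\ge3$
\[ \kappa(\ln n+\ln\ln n)-C\le\frac n{\la_{cb}(OH_n)^2}\le K_n\le\kappa(\ln n+\ln\ln n)+C . \]
In particular, $\la_{cb}(OH_n)\sqrt{(\ln n)/n}$ converges to $\kappa^{-1/2}\approx1.693$.}\medskip

In contrast to the isomorphic theory, the algebra in Theorem 1 cannot be taken hyperfinite.

\medskip\noindent{\bf Theorem 4.} {\it There is an integer $n_0$ such that OH$_{n_0}$, and hence OH, is not completely isometric to a subspace of the predual of an injective von Neumann algebra.}\medskip

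We do not determine the bounded term in Theorem 3. Nor do we decide whether OH embeds into the predual of the hyperfinite III$_1$ factor with distortion arbitrarily close to $1$.

Section 1 collects the results that we quote. Section 2 contains the distributional identity behind the embeddings, and Theorem 1 follows in section 3. In section 4 we calculate $\gamma$, which gives Theorem 2, and prove two estimates for the operators $Ac_kA$. These lead to Theorem 3 in section 5. Theorem 4 is proved in section 6.

\section{Preliminaries}

We write $\tr$ for the usual trace on $M_m$. If $\tau$ is a trace on $N$, then $\Tr=\tr\ten\tau$. The spaces $L_p(N)$ carry their natural operator space structure, for which $S_p^m[L_p(N)]=L_p(M_m\ten N)$. Thus $L_1(N)=N_*^{op}$, and $L_2(N)$ is an operator Hilbert space (see \cite{P2} and \cite[section 1]{J}). In particular, $OH_n=L_2(\ell_\infty^n)$.

A linear map is completely isometric if it induces isometries on $S_p^m[\,\cdot\,]$ for all $m$ \cite[Lemma 1.7]{P2}. The norm of $x$ in $S_p^m[E]$ is the infimum of $\|a\|_{2p}\|v\|_{M_m(E)}\|b\|_{2p}$ over $x=avb$ \cite[Theorem 1.5]{P2}. Let $p<q$ and $1/r=1/p-1/q$. H\"older's inequality and the splitting $a=a^{p/r}a^{p/q}$ of a positive matrix give
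\begin{equation}\label{fac}
\|x\|_{S_p^m[E]}=\inf_{x=\al y\be}\|\al\|_{2r}\|y\|_{S_q^m[E]}\|\be\|_{2r}.
\end{equation}
We may restrict the infimum to invertible $\al,\be$. In particular, the norm of $x=(x_k)$ in $S_1^m[OH_n]$ is
\begin{equation}\label{tn}
\tn x=\inf_{x_k=\al z_k\be}\|\al\|_4\Big(\sum_k\|z_k\|_2^2\Big)^{1/2}\|\be\|_4 .
\end{equation}
Its dual norm for the bracket $\sum_k\tr(x_ky_k)$ is $\|\sum_k\bar y_k\ten y_k\|^{1/2}$. This is both the norm of $(y_k)$ in $M_m(OH_n)$ and the cb-norm of the map $e_k\mapsto y_k$ on OH$_n$ \cite{P1}. The duality persists if $\tr$ is replaced by a positive multiple, in the bracket and in \eqref{tn}.

By \cite[Lemmas 4.1, 4.2 and (4.2)]{J}, the completely $1$-summing norm of $a:OH_n\to OH_n$ satisfies
\begin{equation}\label{td}
\pi_1^o(a)=\sup|\tr(auw)|,\qquad \la_{cb}(OH_n)\,\pi_1^o(id_{OH_n})=n .
\end{equation}
The supremum runs over all $m$ and all complete contractions $w:OH_n\to M_m$ and $u:M_m\to OH_n$. It is unchanged if we allow $\B(H)$, or any injective von Neumann algebra, in place of $M_m$.

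An ultraproduct of spaces $L_p(N_i)$ is completely isometric to $L_p(N)$, where $N=(\prod_\U(N_i)_*)^*$ \cite{Ra}. If all $N_i$ are QWEP, then so is $N$ \cite[Lemma 7.14]{J}.

Let $\D$ be a von Neumann algebra with a normal faithful finite trace $\tau$, \emph{not} assumed normalized. We call $(c_k)$ a \emph{circular system over} $\D$ if $(\tau(1)^{-1/2}c_k)$ is a standard circular system which is free from $\D$ with respect to $\tau/\tau(1)$ \cite{VDN}. Let $\N$ be the generated von Neumann algebra, with the trace still denoted by $\tau$. If $\D$ is QWEP, then so is $\N$ \cite[Theorem 7.15]{J}. We write $E$ for the conditional expectation onto $\D$ and for its matrix amplifications. For $\xi\in\D$ we have
\begin{equation}\label{cov}
E(c_j\xi c_k^*)=E(c_j^*\xi c_k)=\delta_{jk}\tau(\xi)1,\qquad E(c_j\xi c_k)=0 .
\end{equation}
The expectation of a word in the $c_k$, $c_k^*$ and $\D$ is the sum of the nested covariances over all non-crossing pairings \cite{Sp,Sh}. We call this the Wick formula. It shows that the joint distribution of the elements $\xi c_k\eta$ does not change when $\D$ is enlarged, even non-unitally. For projections $e,f\in\D$, the Fock space realization \cite{Sh} gives
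\begin{equation}\label{cnorm}
\|ec_kf\|\le\tau(e)^{1/2}+\tau(f)^{1/2}.
\end{equation}

\section{Balanced operators}

For $b\in M_m\ten\D$ put $m_j(b)=\Tr((b^*b)^j)$. We write $a\sim b$ if $m_j(a)=m_j(b)$ for all $j\ge1$, where $a$ and $b$ may belong to different algebras. Since they are bounded, this implies $\|a\|_p=\|b\|_p$ for all $p$. Let $P,Q\in M_m$ be positive of trace one. We say that $b$ is \emph{$(P,Q)$-balanced} if
\[ (id\ten\tau)((bb^*)^j)=m_j(b)P,\qquad(id\ten\tau)((b^*b)^j)=m_j(b)Q\qquad(j\ge1). \]
For $m=1$ every element is balanced.

\begin{lemma}\label{key}
Let $a,b\in M_m\ten\D$, where $a$ is $(P,Q)$-balanced and $b$ is $(P',Q')$-balanced. Suppose that $z_1,\dots,z_n\in M_m$ satisfy
\[ \sum_kz_k^*Qz_k=1,\qquad\sum_kz_kP'z_k^*=1 . \]
Then $X=a(\sum_kz_k\ten c_k)b$ is $(P,Q')$-balanced. If $a\sim a_0$ and $b\sim b_0$, where $a_0,b_0\in\D_0$ and $c$ is circular over $\D_0$, then $X\sim a_0cb_0$.
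\end{lemma}

\begin{proof}[\bf Proof:]
Let $v$ be a polynomial. Since $bv(b^*b)b^*=bb^*v(bb^*)$, we deduce from \eqref{cov} and the hypotheses that
\begin{align*}
E(Xv(b^*b)X^*)&=\Tr(b^*b\,v(b^*b))\,aa^*,\\
E(X^*v(aa^*)X)&=\Tr(aa^*v(aa^*))\,b^*b .
\end{align*}
Put $U_j=E((XX^*)^j)$ and $V_j=E((X^*X)^j)$, so that $U_0=V_0=1$. Sorting the pairings in the Wick formula by the partner of the first letter gives
\[ U_j=\sum_{i<j}E(XV_iX^*)U_{j-1-i},\qquad V_j=\sum_{i<j}E(X^*U_iX)V_{j-1-i}. \]
By induction, $U_j$ is a polynomial in $aa^*$, $V_j$ is a polynomial in $b^*b$, and
\begin{equation}\label{rec}
U_j=aa^*\sum_{i<j}\Tr(b^*bV_i)U_{j-1-i},\qquad V_j=b^*b\sum_{i<j}\Tr(aa^*U_i)V_{j-1-i}.
\end{equation}
For $j\ge1$ these polynomials have no constant term, and their coefficients depend only on the numbers $m_i(a)$ and $m_i(b)$. Applying $id\ten\tau$ proves both assertions.
\end{proof}

For a possibly unbounded operator $b$ and $R>1$ we write $[b]_R=b\,1_{[1/R,R]}(|b|)$. From now on, $M$ has a normal faithful finite trace $\tau$, unless stated otherwise. Recall that $y\in M_m\ten M$ has closed range if and only if the spectrum of $|y|$ lies in $\{0\}\cup[1/C,C]$ for some $C$. This property is preserved under multiplication by invertible elements.

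\begin{lemma}\label{power}
Let $\si>0$ and let $A(t)=t^{-1/\si}$ on $((0,\infty),dt)$. Let $y\in M_m\ten M$ have closed range and $\|y\|_\si=1$. Then $[y\ten A]_R\sim[A]_R$, and $[y\ten A]_R$ is $(P,Q)$-balanced for
\[ P=(id\ten\tau)(|y^*|^\si),\qquad Q=(id\ten\tau)(|y|^\si). \]
\end{lemma}

\begin{proof}[\bf Proof:]
Let $g(s)=s^{2j}1_{[1/R,R]}(s)$. For $\la\ge0$ we have $\int g(\la A(t))dt=\la^\si\int g(A(t))dt$. Apply this by functional calculus to $|y|$ and $|y^*|$. The closed range ensures that $[y\ten A]_R$ is supported in a bounded interval of $t$'s.
\end{proof}

Let $\omega=(e_{ij})_{i,j}\in M_m\ten\ell_\infty^{m^2}$ be the family of all matrix units. Adding a small multiple of $\omega$ forces the infimum in \eqref{fac} to be attained at invertible weights.

\begin{lemma}\label{normal}
Let $1\le p<q\le2$, $x_0\in M_m\ten M$ and $\eps>0$. Suppose that $x=x_0\oplus\eps\omega$ has norm one in $S_p^m[L_q(M\oplus\ell_\infty^{m^2})]$. Then $x=\al y\be$ with positive invertible $\al,\be\in M_m$ such that $\|\al\|_{2r}=\|y\|_q=\|\be\|_{2r}=1$ and
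\begin{equation}\label{scal}
(id\ten\tau)(|y^*|^q)=\al^{2r},\qquad(id\ten\tau)(|y|^q)=\be^{2r}.
\end{equation}
\end{lemma}

\begin{proof}[\bf Proof:]
We minimize $\|\al^{-1}x\be^{-1}\|_q$ over invertible $\al,\be$ in the unit sphere of $S_{2r}^m$. This quantity is at least $\eps m^{-1}\|\al^{-1}\|\|\be^{-1}\|$, and $\|\al^{-1}\|,\|\be^{-1}\|\ge1$. Hence a minimizer exists. By polar decomposition we may take $\al,\be$ positive. By \eqref{fac}, $y=\al^{-1}x\be^{-1}$ has norm one in $L_q$.

For selfadjoint $h\in M_m$ the function $t\mapsto\|\al e^{-th}\|_{2r}\|e^{th}y\|_q$ is minimal at $0$. Since $q>1$, it is differentiable, with derivative $\Tr(h|y^*|^q)-\tr(h\al^{2r})$ at $0$. This gives the first identity. Varying $\be$ gives the second.
\end{proof}

\section{Embedding of OH and $L_q$}

We fix $1\le p<q\le2$ and define
\[ \frac1r=\frac1p-\frac1q,\qquad\si=\frac{2r}{1+r},\qquad A(t)=t^{-1/\si},\qquad G(t)=t^{-1/q}. \]
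We abbreviate $A_R=[A]_R$ and $G_S=[G]_S$. Let $\D=L_\infty(J)\oplus(M\bar\ten L_\infty(J))$, where the bounded interval $J$ is always taken large enough to carry the truncations under consideration. The function $A$ lives in the first summand and $G$ in the second. If $q=2$, we only consider $M=\ell_\infty^n$. For $x\in M_m\ten M$ we define
\[ \Phi_{R,S}(x)=\begin{cases}A_Rc_1(x\ten G_S)c_2A_R&\text{if }q<2,\\[1mm] \sum_kx_k\ten A_Rc_kA_R&\text{if }q=2.\end{cases} \]
Let $f(R,S)$ be the value of $\|\Phi_{R,S}(1)\|_p$ for $M=\cz$ and $m=1$.

We need two estimates. Let $e,e',g\in\D$ be projections and $\xi\in M_m\ten\D$. By H\"older's inequality and \eqref{cov},
\begin{equation}\label{e1}
\|ec_1\xi c_2e'\|_p\le(m\tau(e))^{\frac1p-\frac12}(\tau(e)\tau(e'))^{\frac12}\|\xi\|_2 .
\end{equation}
If $\xi=g\xi g$, then \eqref{cnorm} gives
\begin{equation}\label{e2}
\|ec_1\xi c_2e'\|_p\le(\tau(e)^{\frac12}+\tau(g)^{\frac12})(\tau(e')^{\frac12}+\tau(g)^{\frac12})\|\xi\|_p .
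\end{equation}

\begin{lemma}\label{growth}
The limit $f(R)=\lim_{S\to\infty}f(R,S)$ exists. It is positive and nondecreasing for $R>1$, and $f(R)\le C(p,q)(1+\ln R)^2$.
\end{lemma}

\begin{proof}[\bf Proof:]
Clearly $f(R,S)>0$, and monotonicity in $R$ follows by compression. For $S<S'$, the function $G_S$ is the average of $G_{S'}$ and $vG_{S'}$ for a suitable sign function $v$. Since $vG_{S'}\sim G_{S'}$, Lemma \ref{key} shows that $f(R,S)\le f(R,S')$.

The support of $A_R$ is covered by $O(1+\ln R)$ projections $1_{[2^i,2^{i+1})}(A)$. Let $e,e'$ be two of them, with traces $a,b$. Then $\|Ae\|\lesssim a^{-1/\si}$ and $\|Ae'\|\lesssim b^{-1/\si}$. By symmetry we may assume $a\le b$.

For $q<2$ we split $G_S$ at $t=a$. The part on $t>a$ has $L_2$-norm $\lesssim a^{1/2-1/q}$. The part on $t\le a$ has $L_p$-norm $\lesssim a^{1/r}$ and support of measure at most $a$. Hence \eqref{e1} and \eqref{e2} give
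\[ \|ec_1G_Sc_2e'\|_p\lesssim a^{\frac1r+\frac12}b^{\frac12}. \]
For $q=2$ the same bound holds for $\|ec_1e'\|_p$ by H\"older's inequality. Since $1/\si=1/2+1/(2r)$, each of the $O((1+\ln R)^2)$ blocks of $\Phi_{R,S}(1)$ has norm $\lesssim(a/b)^{1/(2r)}\le1$.
\end{proof}

\begin{prop}\label{sand}
Let $x\in M_m\ten M$ have closed range and a factorization $x=\al y\be$ as in the conclusion of Lemma \ref{normal}. Then there is a constant $C=C(x)$ such that for $R>C$
\[ f(R/C)\le\liminf_{S\to\infty}\|\Phi_{R,S}(x)\|_p\le\limsup_{S\to\infty}\|\Phi_{R,S}(x)\|_p\le f(CR). \]
\end{prop}

\begin{proof}[\bf Proof:]
Choose $C$ such that the spectra of $\al^{1+r}$, $\be^{1+r}$ and $|y|$ lie in $\{0\}\cup[1/C,C]$. Put $a_R=[\al^{1+r}\ten A]_R$ and $b_R=[\be^{1+r}\ten A]_R$. Since $\si(1+r)=2r$, Lemma \ref{power} shows that $a_R\sim A_R\sim b_R$, that $a_R$ is $(\al^{2r},\al^{2r})$-balanced, and that $b_R$ is $(\be^{2r},\be^{2r})$-balanced.

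Suppose first that $q=2$. For $z_k=\al^{-r}y_k\be^{-r}$, equation \eqref{scal} reads
\[ \sum_kz_k^*\al^{2r}z_k=1=\sum_kz_k\be^{2r}z_k^* . \]
Let $Z=\sum_kz_k\ten c_k$. By Lemma \ref{key},
\begin{equation}\label{exact}
\|a_RZb_R\|_p=f(R,S)\qquad\text{for all }R>1.
\end{equation}
On the other hand, $\Phi_{R,S}(x)$ is equal to
\[ X=(\al^{1+r}\ten A_R)Z(\be^{1+r}\ten A_R). \]
The support projections of $a_{R/C}$, $\al^{1+r}\ten A_R$ and $a_{CR}$ increase in this order, and all three operators are spectral truncations of $\al^{1+r}\ten A$. The same holds for $\be$. Thus $a_{R/C}Zb_{R/C}$ is a compression of $X$, and $X$ is a compression of $a_{CR}Zb_{CR}$. We obtain
\begin{equation}\label{comp}
f(R/C,S)\le\|X\|_p\le f(CR,S).
\end{equation}

For $q<2$ we use instead
\[ Z=(\al^{-r}\ten c_1)\,[y\ten G]_S\,(\be^{-r}\ten c_2). \]
By Lemma \ref{power} and \eqref{scal}, $[y\ten G]_S$ is $(\al^{2r},\be^{2r})$-balanced and $[y\ten G]_S\sim G_S$. We apply Lemma \ref{key} first to $c_1$, with coefficient $\al^{-r}$. We apply it again to $c_2$, with coefficient $\be^{-r}$, over the algebra generated by $\D$ and $c_1$. This proves \eqref{exact}, and \eqref{comp} follows for the operator $X$ defined as before. Finally,
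\[ \Phi_{R,S}(x)-X=A_Rc_1\xi c_2A_R,\qquad\xi=\al\,(y\ten G_S-[y\ten G]_S)\,\be . \]
For large $S$ we have $\xi=\xi_1+\xi_2$, where $\xi_1$ is supported in $\{G\le C/S\}$ and $\xi_2$ in $\{G\ge S/C\}$. Both have pointwise norm $O(G(t))$. Since $p<q<2$, the numbers $\|\xi_1\|_2$, $\|\xi_2\|_p$ and the measure of $\{G\ge S/C\}$ tend to $0$ as $S\to\infty$. By \eqref{e1} and \eqref{e2}, $\|\Phi_{R,S}(x)-X\|_p\to0$ for fixed $R$.
\end{proof}

\begin{cor}\label{limit}
Suppose that $R_i\to\infty$ and $f(CR_i)/f(R_i/C)\to1$ for every $C>1$. Then, for all $x\in M_m\ten M$ and every free ultrafilter $\U$ on the integers,
\[ \lim_{i,\U}\lim_{S,\U}\frac{\|\Phi_{R_i,S}(x)\|_p}{f(R_i)}=\|x\|_{S_p^m[L_q(M)]}. \]
\end{cor}

\begin{proof}[\bf Proof:]
Denote the left side by $\nu(x)\in[0,\infty]$. It is homogeneous and subadditive. Neither side changes if we replace $M$ by $M\oplus\ell_\infty^{m^2}$.

If $x$ has closed range, then Lemma \ref{normal} and Proposition \ref{sand} give the equality for $x\oplus\eps\omega$. In particular, $\nu(0\oplus\eps\omega)=O(\eps)$. Letting $\eps\to0$, we obtain the equality for $x$.

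A general $x$ is the sum of the closed range element $x1_{[\delta,\infty)}(|x|)$ and an element $x'$ with $\|x'\|_\infty\le\delta$. Since $x'=(x'+2\delta)-2\delta$ is a difference of invertible elements, $\nu(x')=O(\delta)$. Let $\delta\to0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem 1:]
For every $i\ge2$ there is a $k\ge1$ with $f(i^{2k+2})\le(1+1/i)f(i^{2k})$. Otherwise $f(i^{2k})$ would grow exponentially in $k$, contrary to Lemma \ref{growth}. The numbers $R_i=i^{2k+1}$ satisfy the hypothesis of Corollary \ref{limit}. Hence the maps $\Phi_{R_i,S}/f(R_i)$ define a complete isometry from the dense subspace $M\subset L_q(M)$ into an ultraproduct of $L_p$ spaces. This proves the theorem for OH$_n$, and for $L_q(M)$ when $M$ has a finite trace. The QWEP statements follow from section 1.

Suppose that an operator space is the closure of a directed union of subspaces, each of which embeds completely isometrically into an $L_p$ space. A further ultraproduct then embeds the whole space, and QWEP is preserved. This gives the case $q=2$, and it reduces the case $q<2$ to $\si$-finite $M$.

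For $\si$-finite $M$ we use Haagerup's reduction theorem \cite{HJX}. It places $L_q(M)$ completely isometrically in the closure of an increasing union of spaces $L_q(M_j)$. Here the $M_j$ are finite algebras, and they are the ranges of normal conditional expectations on a crossed product of $M$ by a discrete abelian group. They are QWEP if $M$ is \cite{Ki}. This completes the proof.
\end{proof}

\section{Norm calculations}

From now on $p=1$ and $q=2$, so that $\si=4/3$. Let $I=[e^{-\ell/2},e^{\ell/2})$ and $\D=L_\infty(I)$. We write $A$ for the function $t^{-3/4}$ on $I$, which is the former $A_R$ for $R=e^{3\ell/8}$. We put $\psi_k=Ac_kA$.

\begin{lemma}\label{gamma}
$\|\psi_1\|_1=\gamma\ell+O(1)$.
\end{lemma}

\begin{proof}[\bf Proof:]
Let $X=\psi_1$, $U=E((1+zXX^*)^{-1})$ and $w=\tau(A^2U)$. For $a=b=A$ the recursion \eqref{rec} gives $U_j=V_j$. Hence $U=1-zwA^2U$ for small $z$, and therefore
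\[ w=F(zw),\qquad\tau\big(XX^*(1+zXX^*)^{-1}\big)=w^2,\qquad\text{where }F(y)=\int_I\frac{dt}{t^{3/2}+y}. \]
These identities extend to all $z>0$ by analyticity. The substitution $y=zw$ is the inverse of the increasing bijection $z=y/F(y)$ of $(0,\infty)$. We use $s=\pi^{-1}\int_0^\infty s^2(1+zs^2)^{-1}z^{-1/2}dz$ and integrate by parts to get
\begin{align*}
\|X\|_1=\frac1\pi\int_0^\infty\frac{w^2\,dz}{\sqrt z}&=\frac1\pi\int_0^\infty\big(F^{3/2}y^{-1/2}-F^{1/2}F'y^{1/2}\big)dy\\
&=\frac4{3\pi}\int_0^\infty F^{3/2}y^{-1/2}dy .
\end{align*}
Put $L=e^{\ell/2}$ and $\theta=\int_0^\infty(1+t^{3/2})^{-1}dt=4\pi/(3\sqrt3)$. Then
\[ \theta y^{-1/3}-(Ly)^{-1}-2L^{-1/2}\le F(y)\le\min\{\theta y^{-1/3},\,2L^{1/2},\,L/y\}. \]
The last two upper bounds show that the complement of $[L^{-3/2},L^{3/2}]$ contributes $O(1)$ to the integral. On this interval,
\[ F^{3/2}y^{-1/2}=\frac{\theta^{3/2}}y\Big(1+O\big((L^{3/2}y)^{-2/3}+(L^{-3/2}y)^{1/3}\big)\Big). \]
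Hence $\|X\|_1=\frac4{3\pi}\theta^{3/2}\cdot\frac{3\ell}2+O(1)$. It remains to note that $\frac2\pi\theta^{3/2}=\gamma$.
\end{proof}

\begin{proof}[\bf Proof of Theorem 2:]
By Lemma \ref{gamma}, Corollary \ref{limit} applies to every sequence $R_i\to\infty$ and every free ultrafilter.
\end{proof}

In the remaining estimates $\ell$ is an even integer, $T$ is a positive integer, and $\N$ is generated by $\D$ and $c_1,\dots,c_n$. For a kernel $g(s,t)=\sum_iu_i(s)v_i(t)$ we write $c_k[g]=\sum_iu_ic_kv_i$. By \eqref{cov},
\begin{equation}\label{ker}
E(c_k[g]\,\xi\,c_k[g']^*)(s)=\int_Ig(s,t)\overline{g'(s,t)}\,\xi(t)\,dt,
\end{equation}
and similarly in the other order. We divide $I\times I$ into the rectangles $[e^i,e^{i+1})\times[e^j,e^{j+1})$. Let $\chi_0$, $\chi_+$ and $\chi_-$ be the indicator functions of the regions $|i-j|\le T$, $i-j>T$ and $j-i>T$. Accordingly, $\psi_k=\psi_k^0+\psi_k^++\psi_k^-$, where $\psi_k^\bullet=c_k[(st)^{-3/4}\chi_\bullet]$. Note that
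\begin{equation}\label{band}
\int_I\chi_0(s,t)\frac{dt}t\le2T+1,\qquad\iint\chi_0\,\frac{ds\,dt}{st}\ge(2T+1)(\ell-2T).
\end{equation}

\begin{lemma}\label{upper}
There are positive invertible $\al,\be\in\N$ such that
\[ \|\al\|_4^4,\ \|\be\|_4^4\le(1+2ne^{-T})\ell,\qquad\|\al^{-1}\psi_k\be^{-1}\|_2^2\le(2T+9)\ell\quad(k\le n). \]
\end{lemma}

\begin{proof}[\bf Proof:]
Let $\rho(t)=1/t$, so that $\tau(\rho)=\ell$. Put
\[ \Theta_k=\psi_k^+\rho^{-1/2}(\psi_k^+)^*,\qquad\Theta_k'=(\psi_k^-)^*\rho^{-1/2}\psi_k^- . \]
We have $s>e^Tt$ on the support of $\chi_+$. Therefore
\[ E\big(\rho^{-1/4}(\psi_k^+)^*\psi_k^+\rho^{-1/4}\big)(t)\le t^{-1}\int_{e^Tt}^\infty s^{-3/2}ds=2e^{-T/2}t^{-3/2}. \]
The operator inside $E$ has the same distribution as $\Theta_k$. Jensen's inequality gives $\tau(\Theta_k^{2/3})\le2e^{-T/3}\ell$, and the same bound holds for $\Theta_k'$. We define
\[ \al^4=\rho+e^{-2T/3}\sum_{k\le n}\Theta_k^{2/3},\qquad\be^4=\rho+e^{-2T/3}\sum_{k\le n}(\Theta_k')^{2/3}. \]
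The first assertion follows.

Since $t^{-1/2}$ is operator decreasing, $\al^{-2},\be^{-2}\le\rho^{-1/2}$. Likewise $\al^{-2}\le(\delta+e^{-2T/3}\Theta_k^{2/3})^{-1/2}$ for $\delta=\inf\rho>0$. Hence
\[ \|\al^{-1}\psi_k^+\be^{-1}\|_2^2\le\tau(\al^{-2}\Theta_k)\le e^{T/3}\tau(\Theta_k^{2/3})\le2\ell, \]
and similarly for $\psi_k^-$. By \eqref{band},
\[ \|\al^{-1}\psi_k^0\be^{-1}\|_2^2\le\|\rho^{-1/4}\psi_k^0\rho^{-1/4}\|_2^2\le(2T+1)\ell . \]
By \eqref{ker}, all covariances between the $\psi_j^0$ and the $\psi_k^\pm$ vanish. The Wick formula then shows that changing the sign of all $\psi_j^0$, while fixing $\D$ and the $\psi_j^\pm$, preserves the joint distribution. This change fixes $\al$ and $\be$. Thus $\al^{-1}\psi_k^0\be^{-1}$ is orthogonal to $\al^{-1}(\psi_k^++\psi_k^-)\be^{-1}$, and the second assertion follows.
\end{proof}

\begin{lemma}\label{lower}
Let $T=\lceil\ln(n\ln n)\rceil$ and $Y_k=c_k[(st)^{-1/4}\chi_0]$. Then $\tau(Y_k^*\psi_k)\ge(2T+1)(\ell-2T)$. Moreover, for all large $n$ and all $\ell$, the operator $\Psi(\xi)=\sum_{k\le n}Y_k\xi Y_k^*$ on $L_2(\N)$ satisfies
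\[ \|\Psi\|\le n(2T+C), \]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}[\bf Proof:]
The first assertion follows from \eqref{ker} and \eqref{band}. Let $g=(st)^{-1/4}\chi_0$, which is real and symmetric. We use the Fock space decomposition \cite{Sh}
\[ L_2(\N)=\bigoplus_{j\ge0}L_2(I^{j+1})\ten(\cz^{2n})^{\ten j}. \]
The basis of $\cz^{2n}$ consists of letters $k$ and $\bar k$, standing for $c_k$ and $c_k^*$. For a letter $\nu$, define creation operators on functions $F(t_0,\dots,t_j)$ and words $\mathbf w$ by
\[ l_\nu(F\ten\mathbf w)=g(s,t_0)F\ten\nu\mathbf w,\qquad r_\nu(F\ten\mathbf w)=F\,g(t_j,s)\ten\mathbf w\nu . \]
Here $s$ is the new first, respectively last, variable. The $l_\nu$ have mutually orthogonal ranges, and so do the $r_\nu$. Their squared norms are at most
\[ \mu=\sup_s\int_I g(s,t)^2dt\le2e^{(T+1)/2}. \]

Left multiplication by $Y_k$ is $l_k+l_{\bar k}^*$, and right multiplication by $Y_k^*$ is $r_{\bar k}+r_k^*$. Let $P_0$ be the projection onto the summand $L_2(I)$, and let $V$ be the integral operator on $L_2(I)$ with kernel $g^2$. Then $l_{\bar k}^*r_{\bar k}=r_{\bar k}l_{\bar k}^*+VP_0$. Hence $\Psi=nVP_0+\Psi'$, where
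\[ \Psi'=\sum_kl_kr_{\bar k}+\sum_kl_{\bar k}^*r_k^*+\sum_kl_kr_k^*+\sum_kr_{\bar k}l_{\bar k}^* . \]
By orthogonality of ranges, the first two sums have norm at most $\sqrt n\mu$ and the last two have norm at most $\mu$. So $\|\Psi'\|\le b:=8en\sqrt{\ln n}$. Moreover, $P_0\Psi'P_0=0$.

Schur's test with the function $t^{-1/2}$ and \eqref{band} give $n\|V\|\le a:=n(2T+1)$. For large $n$ we have $b\le a/2$, and therefore
\[ \|\Psi\|\le\Big\|\begin{pmatrix}a&b\\b&b\end{pmatrix}\Big\|\le a+\frac{b^2}{a-b}\le a+64e^2n .\qedhere \]
\end{proof}

\section{The projection constant of OH$_n$}

Formula \eqref{td} involves matrix algebras, so we have to transfer the preceding estimates. For fixed $\ell$, the algebra $\N$ is a free group factor. It embeds, preserving the trace, into a tracial ultraproduct $\M=\prod_\U(M_d,\tau_d)$, where $\tau_d=\tau(1)\tr/d$ \cite{VDN}. Every element of $M_m\ten\N$ has a representing sequence with the same bound on the operator norm, and $L_p$-norms converge along such a sequence for $p<\infty$. We fix bounded representatives $\psi_{k,d}$ of $\psi_k$. The norm $\tn{\psi_d}$ of $\psi_d=(\psi_{k,d})_{k\le n}$ is calculated with $\tau_d$.

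We shall also use that norms on a finite dimensional space which converge pointwise to a norm converge uniformly on its unit sphere.

\begin{prop}\label{piup}
Let $a$ be the diagonal map on OH$_n$ with entries $a_k$. For every positive integer $T$,
\[ \pi_1^o(a)^2\le\gamma^{-2}(1+2ne^{-T})(2T+9)\sum_k|a_k|^2 . \]
\end{prop}

\begin{proof}[\bf Proof:]
Let $w:OH_n\to M_m$ and $u=(u_k):M_m\to OH_n$ be complete contractions, and put $y_k=w(e_k)$. The functional $x\mapsto\sum_k\tr(x_ky_k)$ is contractive on $S_1^m[OH_n]$. Let $\eps>0$. For large $\ell$, Theorem 2 and the Hahn-Banach theorem provide $W\in M_m\ten\N$ with
\[ \|W\|\le\frac{1+\eps}{\gamma\ell},\qquad y_k=(id\ten\tau)((1\ten\psi_k)W). \]
Let $(W_d)$ represent $W$, with $\|W_d\|\le\|W\|$, and put $W_{k,d}=(u_k\ten id)(W_d)$. Since $u$ is completely contractive, $(W_{k,d})_k$ has norm at most $\|W\|$ in $M_d(OH_n)$.

Take $\al,\be$ from Lemma \ref{upper} and put $z_k=\al^{-1}\psi_k\be^{-1}$. With bounded representatives of these elements, the duality following \eqref{tn} gives
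\begin{align*}
|\tr(auw)|&=\lim_{d,\U}\Big|\sum_ka_k\tau_d(\al_dz_{k,d}\be_dW_{k,d})\Big|\\
&\le\|W\|\,\|\al\|_4\|\be\|_4\Big(\sum_k|a_k|^2\|z_k\|_2^2\Big)^{1/2}.
\end{align*}
We insert the bounds of Lemma \ref{upper} and use \eqref{td}.
\end{proof}

\begin{lemma}\label{trans}
With $Y_k$ and $\Psi$ as in Lemma \ref{lower},
\[ \sum_k\tau(Y_k^*\psi_k)\le\|\Psi\|^{1/2}\lim_{d,\U}\tn{\psi_d}. \]
\end{lemma}

\begin{proof}[\bf Proof:]
The formula for $\Psi$ also defines an operator on $L_2(\M)$. We first show that it has the same norm. The map $\Lambda=\Psi^*\Psi$ preserves positivity. For a selfadjoint contraction $\xi\in\M$ we therefore have $-\Lambda^j(1)\le\Lambda^j(\xi)\le\Lambda^j(1)$, and so
\[ \tau(\xi\Lambda^j(\xi))\le\tau(\Lambda^j(1))\le\tau(1)\|\Psi\|_{\B(L_2(\N))}^{2j}. \]
Thus the spectral measure of $\Lambda$ at $\xi$ is supported in $[0,\|\Psi\|_{\B(L_2(\N))}^2]$. These $\xi$ span a dense subspace, which proves the claim.

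Now choose optimal factorizations $\psi_{k,d}=\al_dz_{k,d}\be_d$ with $\al_d,\be_d$ positive of $L_4$-norm one. For $s>1$ let $e_d=1_{[0,s]}(\al_d)$ and $f_d=1_{[0,s]}(\be_d)$. Their complements have trace at most $s^{-4}$. The bounded sequences $(e_d\al_d)$ and $(f_d\be_d)$ define positive elements $\al,\be\in\M$ of $L_4$-norm at most one. By the Cauchy-Schwarz inequality,
\[ \lim_{d,\U}\Big|\sum_k\tau_d(Y_{k,d}^*e_d\psi_{k,d}f_d)\Big|\le\tau(\al^2\Psi(\be^2))^{1/2}\lim_{d,\U}\tn{\psi_d}\le\|\Psi\|^{1/2}\lim_{d,\U}\tn{\psi_d}. \]
Since the representatives $Y_{k,d}$ and $\psi_{k,d}$ are bounded, the left side is $\sum_k\tau(Y_k^*\psi_k)+O(s^{-4})$. Let $s\to\infty$.
\end{proof}

\begin{proof}[\bf Proof of Theorem 3:]
We may assume that $n$ is large. Let $T=\lceil\ln(n\ln n)\rceil$.

For the first inequality we choose, for each even $\ell>2T$, a matrix size $d=d(\ell)$ with the following two properties:
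\begin{enumerate}
\item[i)] $\|\sum_kx_k\ten\psi_{k,d}\|_1\le(1+1/\ell)\|\sum_kx_k\ten\psi_k\|_1$ for all $m\le\ell$ and all $x_k\in M_m$,
\item[ii)] $\tn{\psi_d}\ge(1-1/\ell)\sqrt n\,(2T+1)(\ell-2T)(2T+C)^{-1/2}$.
\end{enumerate}
Property ii) can be achieved by Lemmas \ref{lower} and \ref{trans}. By duality there is $(y_{k,\ell})_k$ in the unit ball of $M_d(OH_n)$ with $\sum_k\tau_d(\psi_{k,d}y_{k,\ell})=\tn{\psi_d}$. Consider the injective algebra $\mathcal P=\prod_\ell M_{d(\ell)}$ and a free ultrafilter $\mathcal V$. We define $w:OH_n\to\mathcal P$ and $u:\mathcal P\to OH_n$ by
\[ w(e_k)=(y_{k,\ell})_\ell,\qquad u((b_\ell))=\lim_{\ell,\mathcal V}\frac1{\gamma\ell}\sum_k\tau_d(\psi_{k,d}b_\ell)e_k . \]
The map $w$ is completely contractive. So is $u$. Indeed, for $b\in M_m(\mathcal P)$ and $x\in S_1^m[OH_n]$, the bracket of $x$ with $(id\ten u)(b)$ is
\[ \lim_{\ell,\mathcal V}\frac1{\gamma\ell}\Tr\Big(\Big(\sum_kx_k\ten\psi_{k,d}\Big)b_\ell\Big), \]
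and this has modulus at most $\tn x\,\|b\|$ by i) and Theorem 2. Hence \eqref{td} and ii) give
\[ \frac n{\la_{cb}(OH_n)^2}=\frac{\pi_1^o(id_{OH_n})^2}n\ge\frac{|\tr(uw)|^2}n\ge\frac{(2T+1)^2}{\gamma^2(2T+C)}\ge\kappa T-C' . \]

For the second inequality, apply the definition of $K_n$ to a projection $P$ onto OH$_n$ and to the basis $(e_k)$. Since $\|\sum_k\bar e_k\ten e_k\|_{\min}=1$, we get $n\le K_n\|P\|_{cb}^2$.

For the third, let $u:\B(H)\to OH$ be a complete contraction of rank at most $n$, and suppose that $\|\sum_k\bar x_k\ten x_k\|_{\min}\le1$. Then $w(e_k)=x_k$ defines a complete contraction. The sum $\sum_k\|u(x_k)\|^2$ is the squared Hilbert-Schmidt norm of $uw$. Since OH is homogeneous, we may change the orthonormal bases on both sides so that $uw$ is diagonal, with singular values $s_1,\dots,s_n$. We compress to OH$_n$. By \eqref{td} and Proposition \ref{piup} for $a_k=s_k$,
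\[ \sum_k\|u(x_k)\|^2=\sum_ks_k^2\le\gamma^{-2}\Big(1+\frac2{\ln n}\Big)(2T+9)\le\kappa T+C' .\qedhere \]
\end{proof}

\section{Injective von Neumann algebras}

We show that a completely isometric copy of OH remembers the freeness in Theorem 2. De la Salle \cite{dS} proved that unital complete isometries between subspaces of tracial $L_p$ spaces preserve joint moments, under suitable assumptions. Lemma \ref{mom} adapts this idea to Haagerup's $L_1$ spaces.

For an arbitrary von Neumann algebra $N$, the space $L_1(N)$ consists of measurable operators affiliated with the core $(\R,\tau)$ of $N$. They satisfy $\tau(1_{(s,\infty)}(|\varphi|))=\|\varphi\|_1/s$ (see \cite{Te}). We put $Q(\varphi)=\varphi\varphi^*(1+\varphi\varphi^*)^{-1}\in\R$. Integration gives
\begin{equation}\label{logdet}
\tau(\ln(1+\varphi\varphi^*))=\pi\|\varphi\|_1,\qquad\tau(Q(\varphi))=\frac\pi2\|\varphi\|_1 .
\end{equation}
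The same holds for $M_m\ten N$. For a finite algebra $\N$ we may take $\R=\N\bar\ten L_\infty((0,\infty),dt/t^2)$, with $\varphi$ represented by the function $t\mapsto t\varphi$.

\begin{lemma}\label{mom}
Let $\varphi_1,\dots,\varphi_j\in L_1(N)$ and $\varphi_1^{(i)},\dots,\varphi_j^{(i)}\in L_1(N_i)$. Suppose that $\|\sum_kx_k\ten\varphi_k^{(i)}\|_1\to\|\sum_kx_k\ten\varphi_k\|_1$ for all $x_k\in M_j$. Then
\[ \tau\big(Q(\varphi_1^{(i)})\cdots Q(\varphi_j^{(i)})\big)\to\tau\big(Q(\varphi_1)\cdots Q(\varphi_j)\big). \]
\end{lemma}

\begin{proof}[\bf Proof:]
Let $\Delta=\sum_ke_{kk}\ten\varphi_k$ and $Q=Q(\Delta)=\sum_ke_{kk}\ten Q(\varphi_k)$. For selfadjoint $h\in M_j$ with $\|h\|<1$ we claim that
\begin{equation}\label{series}
\pi\|(1+h)^{1/2}\Delta\|_1-\pi\|\Delta\|_1=\sum_{\nu\ge1}\frac{(-1)^{\nu-1}}\nu\Tr((hQ)^\nu).
\end{equation}
Indeed, $\Delta_s=[\Delta]_s$ is bounded and its support has finite trace. Multiplicativity of the Fuglede-Kadison determinant in that finite corner gives
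\[ \Tr\ln(1+\Delta_s^*(1+h)\Delta_s)-\Tr\ln(1+\Delta_s^*\Delta_s)=\sum_{\nu\ge1}\frac{(-1)^{\nu-1}}\nu\Tr\big((hQ(\Delta_s))^\nu\big). \]
As $s\to\infty$, the operators $\Delta_s\Delta_s^*$ increase and converge in measure to $\Delta\Delta^*$, and $Q(\Delta_s)\to Q$ in $L_1(\Tr)$. Monotone convergence and \eqref{logdet} prove \eqref{series}.

We now apply \eqref{series} to the $\varphi_k^{(i)}$, with $\eps h$ in place of $h$. The left sides converge for $-1<\eps<1$. The coefficients of the power series in $\eps$ are uniformly bounded by \eqref{logdet}, so they converge by Vitali's theorem. In particular, $\Tr((hQ^{(i)})^j)\to\Tr((hQ)^j)$. Both sides are homogeneous polynomials in $h$, so by polarization this holds for all $h\in M_j$. For the cyclic shift $h=\sum_ke_{k,k+1}$ we have $\Tr((hQ)^j)=j\,\tau(Q(\varphi_1)\cdots Q(\varphi_j))$.
\end{proof}

\begin{proof}[\bf Proof of Theorem 4:]
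Let $\varphi_0,\dots,\varphi_{2n}\in L_1(N)$ be the image of the basis of OH$_{2n+1}$ under a complete isometry. Put $Q_k=Q(\varphi_k)$ and $Y_k=Q_{2k}-Q_{2k-1}$. We apply Theorem 2 and Lemma \ref{mom}, allowing repetitions in the list of $\varphi$'s. It follows that the joint moments of the $Q_k$ are the limits of those of the elements $Q(\psi_k/(\gamma\ell))$. Hence
\[ c=\frac{\tau(Q_0Y_kQ_0Y_k)}{\tau(Q_0^2)}=\frac{\|Q_0^{1/2}Y_kQ_0^{1/2}\|_2^2}{\|Q_0\|_2^2} \]
does not depend on $k$, on $n$ or on the embedding.

We claim that $c>0$. For $j\ne k$ and $\eps>0$, the row $(\varphi_j,\eps\varphi_k)$ satisfies
\begin{equation}\label{row}
\|(\varphi_j,\eps\varphi_k)\|_1=\tn{(e_{11},\eps e_{12})}=(1+\eps^{4/3})^{3/4}.
\end{equation}
To see this, take $\al=e_{11}$ and $\be=e_{11}+\eps^{1/3}e_{22}$ in \eqref{tn}, and test against $(e_{11},\eps^{1/3}e_{21})$ for the converse. Let $e\in N$ be the left support of $\varphi_0$. By pinching,
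\[ \|(\varphi_0,\eps\varphi_k)\|_1\ge\|(e\varphi_0,\eps(1-e)\varphi_k)\|_1=1+\eps\|(1-e)\varphi_k\|_1 . \]
Letting $\eps\to0$ in \eqref{row}, we find $\varphi_k=e\varphi_k$ for all $k$. If $c=0$, then $Y_1=eY_1e=0$, which means that $\varphi_1\varphi_1^*=\varphi_2\varphi_2^*$. This gives $\|(\varphi_1,\varphi_2)\|_1=\sqrt2$, contrary to \eqref{row}.

Next we estimate the selfadjoint element $Z=\sum_{k=1}^nY_k\ten Y_k^{op}$. In the free model, the element corresponding to $Y_k$ is a function $Y_k(t)$. Its values are contractions in $W^*(\D,c_{2k-1},c_{2k})$ with $E(Y_k(t))=0$, and these algebras are free over $\D$. Thus the contractions $Y_k(t)\ten Y_k(t')^{op}$ are free and have mean zero over $\D\bar\ten\N^{op}$. The operator-valued Voiculescu inequality \cite[Proposition 7.1]{J} bounds their sum by $1+2\sqrt n$. Therefore
\[ (\tau\ten\tau)(Z^{2j})\le(1+2\sqrt n)^{2j-2}(\tau\ten\tau)(Z^2)\qquad(j\ge1) \]
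holds in the free model. Both sides are polynomials in the joint moments, so the inequality also holds in $\R\bar\ten\R^{op}$. We deduce that $\|Z\|_{\min}\le1+2\sqrt n$.

Finally, suppose that $N$ is injective. Then so is $\R$, and the left-right representation of $\R\ten\R^{op}$ on $L_2(\R)$ is contractive for the minimal norm \cite{Co}. Testing it at the vector $Q_0$ yields $cn\le1+2\sqrt n$. This fails for large $n$.
\end{proof}

\begin{thebibliography}{VDN}
\bibitem[BDK]{BDK} J. Bretagnolle, D. Dacunha-Castelle and J.-L. Krivine, \emph{Lois stables et espaces $L^p$}, Ann. Inst. H. Poincar\'e B 2 (1966).
\bibitem[Co]{Co} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976).
\bibitem[dS]{dS} M. de la Salle, \emph{Complete isometries between subspaces of noncommutative $L_p$-spaces}, arXiv:0707.0427.
\bibitem[Gu]{Gu} L. Gurvits, \emph{Classical complexity and quantum entanglement}, J. Comput. System Sci. 69 (2004).
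\bibitem[HJX]{HJX} U. Haagerup, M. Junge and Q. Xu, \emph{A reduction method for noncommutative $L_p$-spaces and applications}, Trans. Amer. Math. Soc. 362 (2010).
\bibitem[HM]{HM} U. Haagerup and M. Musat, \emph{On the best constants in noncommutative Khintchine-type inequalities}, J. Funct. Anal. 250 (2007).
\bibitem[J]{J} M. Junge, \emph{Embedding of the operator space OH and the logarithmic `little Grothendieck inequality'}, Invent. Math. 161 (2005). Numbering as in arXiv:math/0410235.
\bibitem[J0]{J0} M. Junge, \emph{Embeddings of non-commutative $L_p$-spaces into non-commutative $L_1$-spaces, $1<p<2$}, Geom. Funct. Anal. 10 (2000).
\bibitem[J2]{J2} M. Junge, \emph{Operator spaces and Araki-Woods factors: a quantum probabilistic approach}, Int. Math. Res. Pap. (2006).
\bibitem[JP]{JP} M. Junge and J. Parcet, \emph{Operator space embedding of $L_q$ into $L_p$}, arXiv:math/0606596; see also Mem. Amer. Math. Soc. 203 (2010).
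\bibitem[JX]{JX} M. Junge and Q. Xu, \emph{Representation of certain homogeneous Hilbertian operator spaces and applications}, Invent. Math. 179 (2010).
\bibitem[Ki]{Ki} E. Kirchberg, \emph{On non-semisplit extensions, tensor products and exactness of group $C^*$-algebras}, Invent. Math. 112 (1993).
\bibitem[MS]{MS} T. Mai and R. Speicher, \emph{Fuglede-Kadison determinants of matrix-valued semicircular elements and capacity estimates}, arXiv:2406.15922.
\bibitem[P1]{P1} G. Pisier, \emph{The operator Hilbert space OH, complex interpolation and tensor norms}, Mem. Amer. Math. Soc. 122 (1996).
\bibitem[P2]{P2} G. Pisier, \emph{Non-commutative vector valued $L_p$-spaces and completely $p$-summing maps}, Ast\'erisque 247 (1998).
\bibitem[P3]{P3} G. Pisier, \emph{Completely bounded maps into certain Hilbertian operator spaces}, Int. Math. Res. Not. (2004).
\bibitem[PS]{PS} G. Pisier and D. Shlyakhtenko, \emph{Grothendieck's theorem for operator spaces}, Invent. Math. 150 (2002).
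\bibitem[Ra]{Ra} Y. Raynaud, \emph{On ultrapowers of non commutative $L_p$ spaces}, J. Operator Theory 48 (2002).
\bibitem[Sh]{Sh} D. Shlyakhtenko, \emph{$A$-valued semicircular systems}, J. Funct. Anal. 166 (1999).
\bibitem[Sp]{Sp} R. Speicher, \emph{Combinatorial theory of the free product with amalgamation and operator-valued free probability theory}, Mem. Amer. Math. Soc. 132 (1998).
\bibitem[Te]{Te} M. Terp, \emph{$L^p$ spaces associated with von Neumann algebras}, Notes, Copenhagen University, 1981.
\bibitem[VDN]{VDN} D. Voiculescu, K. Dykema and A. Nica, \emph{Free random variables}, CRM Monograph Series 1, 1992.
\bibitem[X]{X} Q. Xu, \emph{Embedding of $C_q$ and $R_q$ into noncommutative $L_p$-spaces, $1\le p<q\le2$}, Math. Ann. 335 (2006).
\end{thebibliography}

\end{document}
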